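# Existence of the Ricci flow from arbitrary bounded measurable metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we show that the Ricci–DeTurck flow can be started from every $L^\infty$ Riemannian metric on a manifold of bounded geometry of dimension $n\ge3$, with no smallness or differentiability assumption. The solution is smooth for $t>0$, satisfies $|\mathrm{Rm}|\le\varepsilon/t$ for any prescribed $\varepsilon>0$, and attains the initial metric both in $L^p_{\rm loc}$ and in the sense of distances. On $\mathbb R^n$ it is global, which removes the smallness hypothesis from the existence theorem of Koch and Lamm. As a byproduct, every Riemannian cone over $S^{n-1}$ is the initial datum of an immortal Ricci flow.

## 1. Introduction

In this paper we study the Ricci–DeTurck flow on a connected manifold $M^n$:
$$\partial_tg=\mathcal D(g):=-2\,\mathrm{Ric}(g)+\mathcal L_Wg,\qquad W^k=g^{ab}\big(\Gamma^k_{ab}(g)-\Gamma^k_{ab}(h)\big).\tag{1.1}$$
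The background $h$ is a fixed complete metric of bounded geometry. This means that its injectivity radius is positive and that its curvature and each covariant derivative of it are bounded. Pulling a solution back by the flow of $-W$ gives a Ricci flow.

For smooth data, short-time existence is due to Hamilton [H1] and DeTurck [DT] on closed manifolds, and to Shi [Sh] on complete manifolds of bounded curvature. On Euclidean space, (1.1) is invariant under $g(x,t)\mapsto g(\lambda x,\lambda^2t)$. The critical class of data is therefore the following one.

**Definition 1.1 ($L^\infty$ metrics).** A measurable symmetric $2$-tensor $\gamma$ is *$\Lambda$-bounded* if $\Lambda^{-1}h\le\gamma\le\Lambda h$ a.e. It is an *$L^\infty$ metric* if this holds for some $\Lambda$. Following [DP], its distance is
$$d_\gamma(x,y)=\sup\{f(x)-f(y):\ f\text{ Lipschitz},\ |df|_\gamma\le1\text{ a.e.}\}.$$
For continuous $\gamma$ this is the Riemannian distance.

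Simon [Si] solved (1.1) for data that are $L^\infty$-close to $h$. Koch and Lamm [KL] obtained global solutions from small $L^\infty$ perturbations of the Euclidean metric. See [BG, CW, LiS] for further developments of this theory. Large bi-Lipschitz constants have been treated under additional control of derivatives, by Lamm and Simon [LS], Chu and Lee [CL], and Lee and Liu [LL]. Chu and Lee point out both the importance of general $L^\infty$ data and the difficulty of obtaining estimates for them. This leaves the following question.

> **(Q)** *Is every $L^\infty$ metric the initial datum of a smooth solution of (1.1)?*

We answer it affirmatively in all dimensions $n\ge3$.

**Theorem 1.2 (Existence without smallness).** *Let $n\ge3$, let $g_0$ be an $L^\infty$ metric on $(M^n,h)$, and let $\varepsilon,T>0$. There are a smooth solution $g$ of (1.1) on $M\times(0,T]$ and a constant $C$ such that:*

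- *(a) $g(t)$ is $C$-bounded, $|\nabla g|\le Ct^{-1/2}$, and $|\mathrm{Rm}(g(t))|_{g(t)}\le\varepsilon/t$;*
- *(b) $g(t)\to g_0$ in $L^p_{\rm loc}$ as $t\to0$, for every $p<\infty$;*
- *(c) $d_{g(t)}\to d_{g_0}$ locally uniformly as $t\to0$;*
- *(d) $\int_0^{r^2}\!\int_{B(x,r)}|\nabla g|^2\le Cr^n$ for all $x\in M$ and $r^2\le\min(1,T)$.*

*If $(M,h)$ is Euclidean space, one can take $T=\infty$, and (d) holds for all $r>0$.*

**Corollary 1.3.** *In the same setting there are a smooth complete Ricci flow $\bar g(t)$, $0<t\le T$, with $|\mathrm{Rm}|\le\varepsilon/t$, and a homeomorphism $\Phi$ of $M$ such that, as $t\to0$,*
$$d_{\bar g(t)}\to\Phi^*d_{g_0}\ \text{ locally uniformly},\qquad \Phi_*\mathrm{vol}_{\bar g(t)}\rightharpoonup\mathrm{vol}_{g_0}.$$

**Remark 1.4.** We comment on the scope of these statements.

(i) On $\mathbb R^n$, (a) and (d) say that $g-h$ has finite norm in the solution space of [KL]. So the existence part of their theorem holds for all $L^\infty$ metrics.

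(ii) For any smooth metric $\gamma$ on $S^{n-1}$, the cone $dr^2+r^2\gamma$ is an $L^\infty$ metric on $\mathbb R^n$. It is thus the initial datum of an immortal Ricci flow. The general existence results for cones known to us require a sign condition on the curvature [De, BC].

(iii) The theorem does not select a canonical flow. Our solution depends on a large parameter, and on a closed manifold its volume at time $T$ can be made arbitrarily large. We do not claim that it preserves lower curvature bounds, or that it converges smoothly where $g_0$ is smooth. Compare [DSS], where smooth convergence is proved under a lower Ricci bound.

(iv) The hypothesis $n\ge3$ is used in Lemma 2.2. Surfaces have a separate theory, based on a conformal structure and an area measure [TY].

The table compares the hypotheses under which (1.1) has been solved.

| Results | Hypothesis on the $L^\infty$ metric $g_0$ |
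|---|---|
| [Si, KL, CW] | $L^\infty$-close to a smooth metric |
| [LS] | $n=4$ and $g_0\in W^{2,2}$ |
| [CL] | $\nabla g_0$ locally small in $L^n$ |
| [LL] | Morrey-type bound on $\nabla g_0$ |
| Theorem 1.2 | none, for $n\ge3$ |

The usual method flows smooth approximations of $g_0$ and passes to a limit. For large data one cannot expect a uniform existence time, since a bi-Lipschitz bound allows necks at arbitrarily small scales. Limits of flows can also lose their initial data [T]. We therefore do not flow approximations of $g_0$ directly.

**Main ideas.** We transplant the iteration of Miao, Nie and Ye [MNY] for the MHD equations, which builds on work of Coiculescu and Palasek [CP]. Every stage of that scheme is an exact solution. One adds a heat-dominated Fourier mode, whose self-interaction, integrated over its short lifetime, changes the low frequencies by a definite amount. A small corrector then restores the equation. Related inverse cascades for the Navier–Stokes equations appear in [CDP], and Cheskidov and Hou [CH] use one to prove existence for infinite-energy data.

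For (1.1), write a diagonal metric in logarithmic variables $u\in\mathbb R^n$. There are exact solutions of the form
$$u+\underbrace{\zeta e^{-\tau}\sin(\lambda y^j)}_{\text{heat-dominated mode}}-\underbrace{e^{-2\tau}\beta(\zeta)}_{\text{inverse cascade}}+\cdots,\qquad \tau=e^{-u_j}\lambda^2t,$$
where $\beta$ is quadratic to leading order. Thus the initial value $u$ can be replaced by an oscillation around $u-\beta$ with almost no effect at later times. We start from a large multiple of $h$, which lies above $g_0$ and flows smoothly. We then lower the initial metric to $g_0$ in infinitely many steps, in the manner of Nash's iteration [N]. Two new difficulties arise.

- The oscillations must not accumulate in $L^\infty$. We find a bounded region of metrics above $g_0$, with vertex $g_0$, in which a suitable mode can always be added without leaving the region.
- The target is only measurable, so each mode must be switched off on a small but arbitrary set. No continuous cutoff can do this efficiently. We use cutoffs with small BMO norm, together with an $L^2$ stability estimate that is uniform over such data.

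**Organization of the paper.** Section 2 contains the modes, the invariant region and the stability estimates. Section 3 states the inductive step (Proposition 3.1) and derives Theorem 1.2 and Corollary 1.3 from it. Section 4 proves Proposition 3.1.

**Notation.** Norms, balls, integrals, $\nabla$ and $\Delta$ refer to $h$. A metric is *tame* if it is a smooth $L^\infty$ metric and each of its covariant derivatives is bounded. Constants $c,C,C_m$ depend only on $(M,h)$ and $\Lambda$, and from Section 3 on also on $L$.

Fix $r_h\in(0,1]$, much smaller than the injectivity radius, so that $\int e^{-d(x,\cdot)/s}\le Cs^n$ for $s\le r_h$. Put
$$\omega_x=e^{-d(x,\cdot)/r_h},\qquad \|k\|_x^2=\int|k|^2\omega_x,\qquad \|k\|_*=\sup_x\|k\|_x .$$

## 2. Preliminaries

By Shi's formula [Sh],
$$\mathcal D(g)=\nabla_a(g^{ab}\nabla_bg)+Q(g)(\nabla g,\nabla g)+Z(g),\tag{2.1}$$
where the bilinear map $Q(g)$ and the term $Z(g)=g^{-1}*g*\mathrm{Rm}(h)$ depend smoothly on the pointwise value of $g$. In a chart, replacing $h$ by the flat metric of the chart gives the operator
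$$\begin{aligned}\mathcal D_0(g)_{ij}=g^{ab}\partial_a\partial_bg_{ij}+\tfrac12g^{ab}g^{pq}\big(&\partial_ig_{pa}\partial_jg_{qb}+2\partial_ag_{jp}\partial_qg_{ib}-2\partial_ag_{jp}\partial_bg_{iq}\\&-2\partial_jg_{pa}\partial_bg_{iq}-2\partial_ig_{pa}\partial_bg_{jq}\big).\end{aligned}\tag{2.2}$$
The difference $\mathcal D(g)-\mathcal D_0(g)$ contains no second derivatives of $g$ and is affine in $\partial g$.

We use the following known facts.

- **(F1)** ([Sh] and standard parabolic theory.) A tame metric generates a unique tame solution, which continues past any time up to which it is uniformly tame. If it exists on $[0,T]$, so do the solutions from nearby tame metrics. They depend continuously on the data, for uniform convergence of each derivative.
- **(F2)** ([CL, Lemma 2.1], after [Sh, Si].) If a tame solution on $[0,t_0]$, $t_0\le1$, is $2\Lambda$-bounded and $|\nabla g|\le t^{-1/2}$, then $|\nabla^mg|\le C_mt^{-m/2}$ for all $m$.
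- **(F3)** ([H2, §17], [P, Lemma 8.3].) Along a complete Ricci flow of bounded curvature, $\frac{d}{dt}d_{g(t)}\ge-C(n)\sqrt A$ at any time when $\mathrm{Ric}\le Ag$ with $A>0$.
- **(F4)** (Bochner formula for the harmonic map flow coupled to Ricci flow; see [H2, §6].) A $4\Lambda$-bounded solution satisfies $(\partial_t-g^{ab}\nabla_a\nabla_b)\mathrm{tr}_gh\le-c|\nabla g|^2+C_h$, with $C_h=0$ if $h$ is flat.
- **(F5)** ([CR].) If $0\ne f\in L^1(\mathbb R^n)$, its Hardy–Littlewood maximal function satisfies $\|\log\mathcal Mf\|_{\rm BMO}\le C(n)$.

Suppose $g=\mathrm{diag}(e^{v_1},\dots,e^{v_n})$ depends only on $\theta=y^j$ and on time $\tau$. Then (2.2) is diagonal, and $\partial_\tau g=\mathcal D_0(g)$ becomes
$$\partial_\tau v=e^{-v_j}\Big(v''+\big(\tfrac12|v'|^2-(v_j')^2\big)e_j\Big),\qquad {}'=\partial_\theta.\tag{2.3}$$

**Lemma 2.1 (Heat-dominated modes).** *Fix $j$. For small $\zeta\in\mathbb R^n$, (2.3) has a solution $v(\zeta;\theta,\tau)$, $\tau\ge0$, that is $2\pi$-periodic in $\theta$ and smooth in all variables. Each of its derivatives is $O(e^{-\tau/2})$. Moreover $|v|+|v'|\le C|\zeta|e^{-\tau/2}$ and*
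$$v(\zeta;\theta,0)=\zeta\sin\theta-\beta^j(\zeta),\qquad\beta^j(\zeta)=\tfrac14\zeta_j\zeta+\tfrac14\big(\tfrac12|\zeta|^2-\zeta_j^2\big)e_j+O(|\zeta|^3).\tag{2.4}$$

*Proof.* Let $X_p$ be the space of functions with continuous Fourier coefficients and finite norm
$$\sum_{m\in\mathbb Z}(1+|m|)^pe^{|m|}\sup_{\tau\ge0}e^{\tau/2}|\hat v(m,\tau)|.$$
Since $X_0$ is a Banach algebra, (2.3) reads $\partial_\tau v-v''=\mathcal N(v)$ with $\mathcal N:X_2\to X_0$ analytic. The lowest-order part of $\mathcal N$ is
$$\mathcal N_2(v)=-v_jv''+\big(\tfrac12|v'|^2-(v_j')^2\big)e_j.$$
Define a bounded operator $\mathcal T:X_0\to X_2$ by
$$\widehat{\mathcal Tf}(m,\tau)=\int_0^\tau e^{-m^2(\tau-s)}\hat f(m,s)\,ds\quad(m\ne0),\qquad\widehat{\mathcal Tf}(0,\tau)=-\int_\tau^\infty\hat f(0,s)\,ds .$$
By the implicit function theorem, the equation $v=\zeta e^{-\tau}\sin\theta+\mathcal T\mathcal N(v)$ has a solution $v=\zeta e^{-\tau}\sin\theta+O(|\zeta|^2)$ in $X_2$, analytic in $\zeta$. This bounds all derivatives in $(\zeta,\theta)$, and (2.3) then bounds those in $\tau$.

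At $\tau=0$ we obtain (2.4) with $\beta^j=\int_0^\infty\widehat{\mathcal N(v)}(0,s)\,ds$. The mean of $\mathcal N_2(\zeta e^{-\tau}\sin\theta)$ is
$$\tfrac12e^{-2\tau}\big[\zeta_j\zeta+(\tfrac12|\zeta|^2-\zeta_j^2)e_j\big].$$
Integrating in $\tau$ gives the expansion of $\beta^j$. ∎

Let $\mathbf e=n^{-1/2}(1,\dots,1)$, $\ell(u)=u\cdot\mathbf e$ and $\rho=1/(20n)$. For $L\ge1$, let $D(u)$ be the distance from $u$ to the half-line $\{s\mathbf e:s\le L\}$. Define
$$F(u)=D(u)-\rho\,\ell(u),\qquad\mathcal U=\{u\in\mathbb R^n:F(u)<0\}.$$
This is a narrow open cone with a rounded top. It is invariant under permutations of the coordinates.

For $u\in\mathcal U$ we have $|u-\ell(u)\mathbf e|<\rho\ell(u)$ and $\ell(u)-L<\rho\ell(u)$. Since $n\ge3$, it follows that
$$u_i>0,\qquad u_i^2\le\tfrac25|u|^2,\qquad|u|\le2\ell(u),\qquad|u|\le3L.\tag{2.5}$$

**Lemma 2.2 (Geometric lemma).** *There are $L_0,\delta_0,c_0>0$, depending only on $n\ge3$, with the following property. If $L\ge L_0$ and $u\in\mathcal U$, there are an index $j$ and a unit vector $z$ such that, for all $\theta$ and all $0\le\kappa\le\delta_0\min(1,|u|)$,*
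$$u+\kappa z\sin\theta-\beta^j(\kappa z)\in\mathcal U,\qquad\ell\big(\beta^j(\kappa z)\big)\ge c_0\kappa^2.$$

*Proof.* In every case we will have $z_j=0$ or $z=u/|u|$. By (2.4) and (2.5),
$$\beta^j(\kappa z)=\kappa^2\big(\tfrac14z_jz+be_j\big)+O(\kappa^3),\qquad b\in[\tfrac1{40},\tfrac18],\quad z_j\ell(z)\ge0.$$
This gives the second claim for small $\delta_0$. Put $y=\kappa z\sin\theta-\beta^j(\kappa z)$, so that $|y|\le2\kappa$. We show that $F(u+y)\le\frac12F(u)$.

If $D(u)\le\rho\ell(u)/2$, then $F(u)\le-\rho|u|/4$. As $F$ is $2$-Lipschitz, $j=1$ and $z=e_2$ work when $\delta_0\le\rho/32$.

Now assume $D(u)>\rho\ell(u)/2$. Let $p$ be the unit vector pointing from the nearest point of the half-line to $u$, and let $\nu=p-\rho\mathbf e$. Since $\sum_ip_i\ge0$, we have $1\le\sum_i|p_i|\le2n\max_ip_i$. So we can choose $j$ with $\nu_j\ge1/(4n)$. Comparing $D(u+y')$ with the distance to the same nearest point gives
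$$F(u+y')\le F(u)+\nu\cdot y'+\frac{|y'|^2}{2D(u)}\qquad\text{for all }y'\in\mathbb R^n.\tag{2.6}$$

*Case 1: $\ell(u)\ge L/2$.* As $n\ge3$, we can take $z$ orthogonal to both $e_j$ and $\nu$. Then $b=\frac18$ and $D(u)\ge\rho L/4$, so
$$F(u+y)\le F(u)-\frac{\kappa^2}{32n}+C\kappa^3+\frac{8\kappa^2}{\rho L}\le F(u)$$
for large $L_0$ and small $\delta_0$.

*Case 2: $\ell(u)<L/2$.* Take $z=u/|u|$. Then $u+y=au+y'$, where $a\in[\frac12,\frac32]$ and $y'=-b\kappa^2e_j+O(\kappa^3)$. On $\{\ell\le L\}$ the functions $D$ and $F$ are homogeneous. Hence $F(au)=aF(u)$, $D(au)\ge\rho|u|/8$, and $au$ has the same vector $\nu$ as $u$. Applying (2.6) at $au$,
$$F(u+y)\le aF(u)-\frac{\kappa^2}{160n}+C\kappa^3+\frac{C\kappa^4}{|u|}\le\tfrac12F(u)$$
for small $\delta_0$. ∎

**Definition 2.3 (Mean oscillation and mollifiers).** For $r\le r_h$ put
$$[\gamma]_r=r+\sup_{x\in M,\ s\le r}\ \inf_G\Big(\frac1{|B(x,s)|}\int_{B(x,s)}|\gamma-G|^2\Big)^{1/2},\qquad[\gamma]_0=\lim_{r\to0}[\gamma]_r .$$
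Here $G$ ranges over tensors that are parallel along the geodesics from $x$. As in [GW], set
$$\gamma^{(s)}(x)=\int_{T_xM}\varphi_s(v)\,\Pi_v\gamma(\exp_xv)\,dv,$$
where $\varphi_s\ge0$ is a radial mollifier supported in $\{|v|<s\}$ and $\Pi_v$ is parallel transport back to $x$.

If $\gamma$ is $\Lambda$-bounded, then $\gamma^{(s)}$ is tame and $\Lambda$-bounded. Subtracting $G$ before mollifying gives the usual bounds, for $s\le r$ and $m\ge1$:
$$s^m|\nabla^m\gamma^{(s)}|\le C_m[\gamma]_{4r},\qquad\int_{B(x,s)}|\gamma-\gamma^{(s)}|^2\le Cs^n[\gamma]_{4r}^2,\qquad[\gamma^{(s)}]_r\le C[\gamma]_{4r}.\tag{2.7}$$

For a family of metrics define the potential
$$\phi[g](t)=\int_0^te^{(t-s)\Delta}|\nabla g(s)|^2\,ds .$$
In the next lemma the two metrics need not be uniformly close. The convex weight is modelled on Uchiyama's proof of the Carleson embedding theorem.

**Lemma 2.4 (Energy estimate).** *There is $\phi_0>0$ with the following property. Let $g,\hat g$ be smooth, uniformly tame, $4\Lambda$-bounded families on $[0,t_0]$, with $t_0\le r_h^2$ and $\phi[g],\phi[\hat g]\le\phi_0$. Suppose that $g$ solves (1.1), and set $E=\partial_t\hat g-\mathcal D(\hat g)$ and $k=g-\hat g$. If $\omega=e^{-d(x,\cdot)/s}$ with $\sqrt{t_0}\le s\le r_h$, then*
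$$\sup_t\int|k|^2\omega+\int_0^{t_0}\!\!\int|\nabla k|^2\omega\le C\int|k(0)|^2\omega+C\int_0^{t_0}\!\!\int|E|\,\omega .$$

*Proof.* Let $N=|\nabla g|^2+|\nabla\hat g|^2$ and $\phi=\phi[g]+\phi[\hat g]$, so that $\partial_t\phi=\Delta\phi+N$. By (2.1),
$$\partial_tk=\nabla_a(g^{ab}\nabla_bk+f^a)+f^0-E,$$
where $|f^a|\le CN^{1/2}|k|$ and $|f^0|\le CN^{1/2}|\nabla k|+C(1+N)|k|$.

Test this with $\psi k$ for a positive weight $\psi$. Young's inequality and $|k|\le C$ give
$$\frac d{dt}\int\psi|k|^2+c\int\psi|\nabla k|^2\le\int\partial_t\psi\,|k|^2+C_1\int\Big(\frac{|\nabla\psi|^2}\psi+(1+N)\psi\Big)|k|^2+C_1\int\psi|E|.\tag{2.8}$$
Choose $\psi=\omega H(\phi)$, where
$$H(\phi)=1-A_1\phi+A_2\phi^2,\qquad A_1=2C_1,\qquad A_2\ge A_1^2,\qquad\phi_0=\frac{A_1}{8A_2}.$$
On $[0,2\phi_0]$ we have $\frac12\le H\le1$ and $-A_1\le H'\le-C_1$. Integration by parts yields
$$\int\partial_t\psi\,|k|^2\le-C_1\int N|k|^2\omega-2A_2\int|\nabla\phi|^2|k|^2\omega+A_1\int|\nabla\phi|\,\big|\nabla(\omega|k|^2)\big|.$$
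The first term on the right cancels the term containing $N$ in (2.8). Since $|\nabla\omega|\le t_0^{-1/2}\omega$, the last term and the term containing $|\nabla\psi|^2/\psi$ are together at most
$$\frac c4\int|\nabla k|^2\omega+CA_1^2\int|\nabla\phi|^2|k|^2\omega+\frac C{t_0}\int|k|^2\omega ,$$
with $C$ independent of $A_2$. Take $A_2\ge CA_1^2$ and apply Gronwall's inequality. ∎

**Lemma 2.5 (Small oscillation).** *There is $\mu_0>0$ with the following property. If $\gamma$ is tame and $\Lambda$-bounded and $[\gamma]_{4r}\le\mu\le\mu_0$, then the solution $g$ from $\gamma$ exists on $[0,r^2]$, is $2\Lambda$-bounded, and satisfies $\phi[g]\le\phi_0$ and*
$$\phi[g]+t^{1/2}|\nabla g|+t|\nabla^2g|\le C\mu^{1/4},\qquad t^{m/2}|\nabla^mg|\le C_m.\tag{2.9}$$

*Proof.* Consider the maximal interval in $[0,r^2]$ on which $g$ exists, is $2\Lambda$-bounded, and satisfies $\phi[g]\le\phi_0$ and $t^{1/2}|\nabla g|\le1$. On this interval (F2) gives the second bound in (2.9).

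Fix $t$ in the interval and $x\in M$, and put $s=\sqrt t$. Apply Lemma 2.4 on $[0,t]$ with the time-independent metric $\hat g=\gamma^{(s)}$ and with $\omega=e^{-d(x,\cdot)/s}$. By (2.7) and $t\le\mu$,
$$\phi[\hat g]\le C\mu^2,\qquad|E|\le C\mu/t,\qquad\int|k(0)|^2\omega\le C\mu^2s^n .$$
Consequently
$$\int|g(t)-\gamma^{(s)}|^2\omega+\int_0^t\!\!\int|\nabla g|^2\omega\le C\mu s^n.\tag{2.10}$$
Interpolating on $B(x,s)$ between (2.10) and the higher derivative bounds, we get
$$s^m\big|\nabla^m(g(t)-\gamma^{(s)})\big|(x)\le C\mu^{1/4}\qquad(m=0,1,2).$$
With (2.7), this proves the first and second derivative bounds in (2.9). It also shows that $g$ is $\frac32\Lambda$-bounded if $\mu_0$ is small.

In $\phi[g](x,t)$, the times in $[t/2,t]$ contribute at most $C\mu^{1/2}$ by the gradient bound. For earlier times the heat kernel is at most $Cs^{-n}\omega$, so they contribute at most $C\mu$ by (2.10).

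For small $\mu_0$, all the defining bounds of the interval are strictly improved. By (F1) the interval is $[0,r^2]$. ∎

**Proposition 2.6 (The solution map).** *After decreasing $\mu_0$, the following holds. Let $\gamma$ be $\Lambda$-bounded, equal to a tame metric outside a compact set, and satisfy $[\gamma]_{16r}\le\mu\le\mu_0$. As $s\to0$, the solutions from $\gamma^{(s)}$ converge to a solution $S_t\gamma$, $0<t\le r^2$. It is $2\Lambda$-bounded and obeys (2.9), and $\|S_t\gamma-\gamma\|_*\to0$ as $t\to0$. If $\gamma'$ satisfies the same hypotheses, then for $x\in M$ and $t\le r^2$,*
$$\|S_t\gamma-S_t\gamma'\|_x\le C\|\gamma-\gamma'\|_x,\qquad d_{S_t\gamma}\ge d_\gamma-C\sqrt t.\tag{2.11}$$

*Proof.* By (2.7), Lemma 2.5 applies to every $\gamma^{(s)}$ with $s\le r$. Also $\|\gamma^{(s)}-\gamma\|_*\to0$. Lemma 2.4 shows that the corresponding solutions $g^s$ are Cauchy in $\|\cdot\|_*$, uniformly on $[0,r^2]$. By (2.9) they converge smoothly for $t>0$. Everything except the distance bound follows.

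Each $g^s$ satisfies $|\mathrm{Rm}|\le C/t$ and $|W|\le C/\sqrt t$. The flow of $-W$ moves points by at most $C\sqrt t$, so (F3) gives
$$d_{g^s(t)}\ge d_{\gamma^{(s)}}-C\sqrt t .$$

Let $f$ be Lipschitz with $|df|_\gamma\le1$ a.e., and let $f^{(s)}$ be its mollification. Then $df^{(s)}(X)$ is the $\varphi_s$-average of $df$ evaluated on Jacobi fields, which differ from the parallel translates of $X$ by $O(s^2)|X|$. By the Cauchy–Schwarz inequality, $|df^{(s)}|_{\gamma^{(s)}}\le1+Cs^2$. Hence $\liminf_{s\to0}d_{\gamma^{(s)}}\ge d_\gamma$, which completes the proof. ∎

We also write $S_t\gamma$ for the maximal tame continuation of this solution. For tame $\gamma$ it is the classical solution, by Lemma 2.4.

## 3. Induction scheme

For an $L^\infty$ metric $\gamma$, let $u_\gamma(x)\in\mathbb R^n$ list the logarithms of the eigenvalues of $\gamma(x)$ relative to $g_0(x)$. Their order will not matter.

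### 3.1. Parameters

Let $h(t)$ be the solution of (1.1) with $h(0)=h$. Since $\mathcal D(Kg)=\mathcal D(g)$, the family $g_*(t)=Kh(t/K)$ is also a solution. We choose the parameters in the following order.

1. Take $K$ so large that $g_*$ exists on $[0,T]$, that $|\mathrm{Rm}(g_*)|_{g_*}\le\varepsilon/(2T)$ there, and that $u=u_{Kh}$ satisfies $|u-\ell(u)\mathbf e|<\rho\ell(u)$ a.e. The last condition can be met because $u_{Kh}=u_h+\sqrt n(\log K)\mathbf e$ and $u_h$ is bounded.
2. Take $L\ge L_0$ with $\ell(u_{Kh})\le L$ a.e. Then $u_{Kh}\in\mathcal U$ a.e.
3. Take $\Lambda$ such that $g_0$, each $g_*(t)$, and every $\gamma$ with $u_\gamma\in\mathcal U$ a.e. are $\Lambda$-bounded.
4. Take $\mu_1\le\mu_0/2$ small, depending on these choices and on $\varepsilon$.

### 3.2. Iterative procedure

Call $\gamma$ *admissible* if $u_\gamma\in\mathcal U$ a.e. and $\gamma=Kh$ outside a compact set. By (2.5), admissible metrics satisfy $\gamma\ge g_0$ a.e. Fix $o\in M$ and define
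$$J(\gamma)=\int\ell(u_\gamma)\,\omega_o\in[0,\infty).$$

**Proposition 3.1 (Inductive step).** *For sufficiently small $\mu_1$ there is $c_1>0$ with the following property. Let $\gamma$ be admissible with $[\gamma]_{16r}\le\mu_1$, and suppose that $S_t\gamma$ exists on $(0,T]$. Given $\eta>0$, $t_*\in(0,T]$ and $m\in\mathbb N$, there is an admissible $\gamma'$ such that $S_t\gamma'$ exists on $(0,T]$ and*
$$|\gamma'-\gamma|\le\mu_1,\qquad[\gamma']_0\le[\gamma]_0+\eta,\tag{3.1}$$
$$J(\gamma')\le J(\gamma)-c_1\|\gamma-g_0\|_o^2+\eta,\tag{3.2}$$
$$\|S_t\gamma'-S_t\gamma\|_{C^m}\le\eta\qquad(t_*\le t\le T).\tag{3.3}$$

**Proposition 3.1 implies Theorem 1.2.** Fix a small $\eta<\mu_1$, and let $\eta_q=2^{-q}\eta$, $\gamma_1=Kh$ and $t_0=T$.

Suppose $\gamma_q$ has been constructed with $[\gamma_q]_0\le\sum_{i<q}\eta_i<\mu_1$. Choose $r_q$ with $[\gamma_q]_{16r_q}\le\mu_1$. Then choose $t_q\le\min(r_q^2,t_{q-1}/2)$ such that
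$$\|S_t\gamma_q-\gamma_q\|_o\le\eta_q\qquad(0<t\le t_q).\tag{3.4}$$
Proposition 3.1, applied with $\eta_q$, $t_q$ and $m=q+1$, produces $\gamma_{q+1}$. By (3.1),
$$[\gamma_{q+1}]_{16r_q}\le2\mu_1.\tag{3.5}$$
By (3.3), the solutions $S_t\gamma_q$ converge smoothly for $t>0$ to a solution $g$ of (1.1), and
$$\|g(t)-S_t\gamma_q\|_{C^2}\le2\eta_q\qquad(t_q\le t\le T).\tag{3.6}$$

*Proof of (a).* On $[t_1,T]$ we have $\|g-g_*\|_{C^2}\le\eta$, which gives (a) for small $\eta$.

For $t\in[t_{q+1},t_q]$, combine (3.6) for $\gamma_{q+1}$ with (3.5) and (2.9). We find that $g(t)$ is $3\Lambda$-bounded and that
$$t|\mathrm{Rm}(g)|_g\le Ct\big(1+|\nabla g|^2+|\nabla^2g|\big)\le C\mu_1^{1/4}\le\varepsilon .$$
The second inequality also gives the gradient bound.

*Proof of (b).* Summing (3.2) gives
$$c_1\sum_q\|\gamma_q-g_0\|_o^2\le J(\gamma_1)+\eta,$$
so $\|\gamma_q-g_0\|_o\to0$. For $t\in[t_{q+1},t_q]$, estimates (3.6), (2.11) and (3.4) give
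$$\begin{aligned}\|g(t)-g_0\|_o&\le C\eta_q+\|S_t\gamma_{q+1}-S_t\gamma_q\|_o+\|S_t\gamma_q-\gamma_q\|_o+\|\gamma_q-g_0\|_o\\&\le C\big(\eta_q+\|\gamma_{q+1}-g_0\|_o+\|\gamma_q-g_0\|_o\big).\end{aligned}$$
This tends to zero. Since $g$ is bounded, (b) follows.

*Proof of (c).* We have $\gamma_{q+1}\ge g_0$, and hence $d_{\gamma_{q+1}}\ge d_{g_0}$. For $t\in[t_{q+1},t_q]$, (2.11) and (3.6) give
$$d_{g(t)}\ge(1-C\eta_q)\big(d_{g_0}-C\sqrt t\big).$$

The functions $d_{g(t)}$ are uniformly Lipschitz. Let $d_\infty$ be any locally uniform limit along a sequence $s_i\to0$. We have just shown that $d_\infty\ge d_{g_0}$.

By (b), we may assume $g(s_i)\to g_0$ a.e. Fix $x$, and put $f_i=d_{g(s_i)}(x,\cdot)$ and $f=d_\infty(x,\cdot)$. For each smooth vector field $X$ we have $df_i(X)\le|X|_{g(s_i)}$ a.e. Since $df_i\rightharpoonup df$ weak-$*$, it follows that $df(X)\le|X|_{g_0}$ a.e. Using countably many $X$, we get $|df|_{g_0}\le1$ a.e. Therefore $d_\infty\le d_{g_0}$, and (c) follows.

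*Proof of (d).* Let $\sigma=\mathrm{tr}_gh$ and $f=e^{A\sigma}$. By (F4),
$$\partial_tf-\nabla_a(g^{ab}\nabla_bf)\le Af\big(-c|\nabla g|^2+C_h-cA|\nabla\sigma|^2+C|\nabla g||\nabla\sigma|\big).$$
For a fixed large $A$, the right side is at most $-c|\nabla g|^2+CC_h$. Also $0\le f\le C$ and $|\nabla f|\le C|\nabla g|$.

Multiply by $\chi^2$, where $\chi=1$ on $B(x,r)$, $\chi=0$ outside $B(x,2r)$ and $|\nabla\chi|\le C/r$. Integrating over $M\times[s,r^2]$ and using Young's inequality gives
$$\int_s^{r^2}\!\!\int\chi^2|\nabla g|^2\le Cr^n(1+C_hr^2).$$
Now let $s\to0$.

*The Euclidean case.* Perform the construction with $T=1$. Then $g(\frac12)$ is tame and $|g(\frac12)-Kh|\le\eta<\mu_1$. This bound is invariant under dilations, so Lemma 2.5 applies to every dilate of $g(\frac12)$, with $\mu=2\mu_1$ and $r=\mu_1/4$.

Scaling back, $g$ extends to all $t>0$ and stays $2\Lambda$-bounded for $t\ge\frac12$. It also satisfies
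$$|\nabla g|^2+|\nabla^2g|\le\frac{C\mu_1^{1/4}}{t-\frac12}.$$
This gives (a) for $t\ge1$. The proof of (d) works for every $r$, since $C_h=0$. ∎

**Proof of Corollary 1.3.** We may take $\varepsilon$ so small that $|\mathrm{Ric}|\le1/(4t)$. Solve $\partial_t\Phi_t=-W\circ\Phi_t$ with $\Phi_{t_1}=\mathrm{id}$. Then $\bar g(t)=\Phi_t^*g(t)$ is a complete Ricci flow.

Since $|W|\le C/\sqrt t$, the maps $\Phi_t$ converge uniformly to a continuous proper map $\Phi$, and $d(\Phi_t,\Phi)\le C\sqrt t$. The two convergence statements follow from (b) and (c).

Suppose $\Phi(x)=\Phi(y)$. The Ricci bound gives, for $s<t_1$,
$$d_{\bar g(t_1)}(x,y)\le(t_1/s)^{1/4}d_{\bar g(s)}(x,y)\le C(t_1/s)^{1/4}\sqrt s .$$
Letting $s\to0$ shows that $x=y$. Thus $\Phi$ is proper and injective. By invariance of domain and connectedness, it is a homeomorphism. ∎

## 4. Proof of Proposition 3.1

We use three parameters.

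- The amplitude $\delta\le\delta_0$ is small in terms of $\mu_1$, and is independent of $\gamma$.
- The accuracy $\alpha>0$ will tend to zero.
- The frequency $\lambda$ is chosen last.

Constants $C'$ may depend on everything except $\lambda$. Constants $C$ do not depend on $\gamma$, $\delta$, $\alpha$ or $\lambda$.

### 4.1. Construction of the metric $\gamma'$

Almost every $x\in M$ is a Lebesgue point of both $g_0$ and $\gamma$ at which $u=u_\gamma(x)\in\mathcal U$. At such a point, compose normal coordinates with a linear map to obtain coordinates $y$ in which
$$g_0(x)=\mathrm{Id},\qquad\gamma(x)=G:=\mathrm{diag}(e^{u_i}).$$
The linear map and its inverse are bounded by $C$.

Take $j$ and $z$ from Lemma 2.2, and let $\kappa=\delta\min(1,|u|)$. With $v$ from Lemma 2.1, define
$$P(\xi,\theta,\tau)=\mathrm{diag}\big(e^{u_i+v_i(\xi\kappa z;\theta,\tau)}\big),\qquad\xi\in[0,1].$$
Then $P(0,\cdot,\cdot)=G$ and
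$$|P-G|+|\partial_\theta P|+|\partial_\xi P|\le C\delta e^{-\tau/2}.\tag{4.1}$$

By Lemma 2.2, the logarithms of the eigenvalues of $P(\xi,\theta,0)$ range over a compact subset of $\mathcal U$. Hence there is $\alpha_x\in(0,\alpha]$ with the following property. If $A_0$ and $A$ are symmetric matrices with $|A_0-\mathrm{Id}|+|A-G|\le\alpha_x$, then for all $\xi$ and $\theta$ the matrix $A+P(\xi,\theta,0)-G$ is positive, and its logarithmic eigenvalues relative to $A_0$ lie in $\mathcal U$.

For a ball $B$ centred at $x$, let
$$Y_B=\{y\in B:|g_0-\mathrm{Id}|+|\gamma-G|>\alpha_x\}.$$
Since $x$ is a Lebesgue point, all sufficiently small such balls satisfy
$$|Y_B|\le\alpha e^{-1/\alpha}|B|.\tag{4.2}$$
By Vitali's covering theorem, we can select finitely many of these balls, with disjoint closures and radii at most $r_h$, so that
$$\int_{M\setminus\bigcup B}\omega_o\le\alpha.\tag{4.3}$$
Each selected ball carries its own $y,u,G,j,z,\kappa,P$.

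On each ball we use two cutoffs. The first is $\chi\in C_c^\infty(B)$, with $0\le\chi\le1$ and $|B\cap\{\chi\ne1\}|\le\alpha|B|$. The second is defined in the coordinates $y$ by
$$\sigma=\big(1+\alpha\log\mathcal M\mathbf 1_{Y_B}\big)_+,$$
with $\sigma=0$ if $Y_B$ is null. By (F5), the weak type $(1,1)$ inequality and (4.2),
$$0\le\sigma\le1,\qquad\sigma=1\text{ a.e. on }Y_B,\qquad\|\sigma\|_{\rm BMO}\le C\alpha,\qquad|B\cap\{\sigma>0\}|\le C\alpha|B|.\tag{4.4}$$
Define $\gamma'=\gamma$ outside the balls, and
$$\gamma'=\gamma+P\big(\chi(1-\sigma),\lambda y^j,0\big)-G\qquad\text{on each }B.\tag{4.5}$$

Each weight $\omega_{x'}$, $x'\in M$, varies by a bounded factor on each ball. We will therefore use the following implication repeatedly. If $f\ge0$ and $\int_Bf\le C\alpha|B|$ for every selected ball, then $\sum_B\int_Bf\,\omega_{x'}\le C\alpha$, uniformly in $x'$.

### 4.2. Main estimates for $\gamma'$

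**Proposition 4.1.** *For small $\delta$ the metric $\gamma'$ is admissible, and*
$$|\gamma'-\gamma|\le\mu_1,\qquad[\gamma']_0\le[\gamma]_0+C\alpha^{1/2},$$
$$\limsup_{\lambda\to\infty}J(\gamma')\le J(\gamma)-c\delta^2\|\gamma-g_0\|_o^2+C\alpha .$$

*Proof.* Almost everywhere on $Y_B$ we have $\sigma=1$, so $\gamma'=\gamma$ there. On $B\setminus Y_B$, the choice of $\alpha_x$ gives $u_{\gamma'}\in\mathcal U$. Thus $\gamma'$ is admissible. By (4.1), $|\gamma'-\gamma|\le C\delta\le\mu_1$.

On each ball, $\gamma'-\gamma=\Xi(y,\sigma(y))$, where $\Xi$ is smooth, compactly supported in $y$, and satisfies $|\partial_\sigma\Xi|\le C$. As $0\le\sigma\le1$, (4.4) bounds the quadratic mean oscillation of $\sigma$ by $C\alpha^{1/2}$. The contribution of the smooth dependence on $y$ vanishes as the radius tends to zero. This proves the bound on $[\gamma']_0$.

Let $B^\circ=\{\chi=1,\ \sigma=0\}\setminus Y_B$. This set does not depend on $\lambda$, and $|B\setminus B^\circ|\le C\alpha|B|$. Note that $\ell(u_\gamma)=n^{-1/2}\log\det(g_0^{-1}\gamma)$. On $B^\circ$, (2.4) therefore gives
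$$\ell(u_{\gamma'})-\ell(u_\gamma)=\kappa\,\ell(z)\sin(\lambda y^j)-\ell\big(\beta^j(\kappa z)\big)+O(\alpha).$$
The integral of the first term against $\omega_o$ over $B^\circ$ tends to zero by the Riemann–Lebesgue lemma. By Lemma 2.2 and $|u|\le3L$, on $B^\circ$ we have
$$\ell\big(\beta^j(\kappa z)\big)\ge c_0\kappa^2\ge c\delta^2|G-\mathrm{Id}|^2\ge c\delta^2|\gamma-g_0|^2-C\alpha .$$
All integrands are bounded, and by (4.3) the complement of $\bigcup B^\circ$ has $\omega_o$-measure at most $C\alpha$. Summing over the balls completes the proof. ∎

### 4.3. Construction of the approximate solution

Choose a mollification $\tilde\gamma=\gamma^{(s)}$, $s\le r$, with $\|\tilde\gamma-\gamma\|_*\le\alpha$. Let $\tilde g$ be the tame solution from $\tilde\gamma$ on $[0,r^2]$. It obeys (2.9). By Lemma 2.4 and the construction of $S_t\gamma$,
$$\|\tilde g(t)-S_t\gamma\|_*\le C\alpha\qquad(t\le r^2).\tag{4.6}$$
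Define $\hat g=\tilde g+w$, where $w=0$ outside the balls and
$$w(y,t)=P\big(\chi(y),\lambda y^j,e^{-u_j}\lambda^2t\big)-G\qquad\text{on each }B.$$
This is the sum of a heat-dominated mode and the inverse cascade that it drives. It is smooth, because the rough cutoff $\sigma$ has been left out.

Put $e_\lambda(t)=\exp(-\frac12e^{-3L}\lambda^2t)$. Lemma 2.1 and (4.1) give
$$|w|\le C\delta e_\lambda,\qquad|\partial w|\le(C\delta\lambda+C')e_\lambda,\qquad|\partial^2w|\le(C\lambda^2+C'\lambda)e_\lambda.\tag{4.7}$$
It follows that
$$\phi[\hat g]\le2\phi[\tilde g]+2\int_0^{r^2}\sup_M|\nabla w|^2\,dt\le C\mu_1^{1/4}+C\delta^2+C'\lambda^{-2}.$$
Thus, for small $\mu_1,\delta$ and large $\lambda$, the family $\hat g$ is $4\Lambda$-bounded and $\phi[\hat g]\le\phi_0$.

**Proposition 4.2 (Estimates for the error).** *The error $E=\partial_t\hat g-\mathcal D(\hat g)$ satisfies*
$$\sup_{x'}\int_0^{r^2}\!\!\int|E|\,\omega_{x'}\le C\alpha+C'\lambda^{-1},$$
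*and $\|\gamma'-\hat g(0)\|_*^2\le C\alpha$.*

*Proof.* The error vanishes outside the balls. On a ball, write (2.2) as
$$\mathcal D_0(g)=g^{ab}\partial_a\partial_bg+Q_0(g)(\partial g,\partial g).$$
For constant $\xi$, the metric $P(\xi,\lambda y^j,e^{-u_j}\lambda^2t)$ solves $\partial_tg=\mathcal D_0(g)$, by (2.3). Terms in which a derivative falls on $\chi$ are of order at most $C'\lambda e_\lambda$. Hence
$$\partial_tw=(G+w)^{ab}\partial_a\partial_bw+Q_0(G+w)(\partial w,\partial w)+O(C'\lambda e_\lambda).$$

The derivatives of $\tilde g$ are bounded by $C'$, and $\mathcal D-\mathcal D_0$ is affine in first derivatives. So (4.7) also gives
$$\mathcal D(\tilde g+w)-\mathcal D(\tilde g)=(\tilde g+w)^{ab}\partial_a\partial_bw+Q_0(\tilde g+w)(\partial w,\partial w)+O(C'\lambda e_\lambda).$$

Since $\tilde g$ solves (1.1), $E$ is the difference of these two expressions. Using (4.7) and $|\tilde g(t)-\tilde\gamma|\le C't$, we get
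$$|E|\le\big(C\lambda^2|\tilde\gamma-G|+C'\lambda^2t+C'\lambda\big)e_\lambda ,$$
and therefore
$$\int_0^{r^2}|E|\,dt\le C|\tilde\gamma-\gamma|+C|\gamma-G|+C'\lambda^{-1}.$$
By (4.2), $\int_B|\gamma-G|\le C\alpha|B|$. Together with $\|\tilde\gamma-\gamma\|_*\le\alpha$, this proves the first estimate.

For the second, (4.1) and (4.5) give $|\gamma'-\hat g(0)|\le|\gamma-\tilde\gamma|+C\sigma$ on each ball. Outside the balls the difference is $\gamma-\tilde\gamma$. Now apply (4.4). ∎

### 4.4. Estimates of the corrector

By Proposition 4.1, $\gamma'$ is $\Lambda$-bounded and $[\gamma']_{16r}\le2\mu_1$. Hence $S_t\gamma'$ exists on $(0,r^2]$ and satisfies (2.9), with constants independent of $\alpha$ and $\lambda$.

Apply Lemma 2.4 to $\hat g$ and to the solutions from the mollifications of $\gamma'$, and pass to the limit. By Proposition 4.2, the corrector $S_t\gamma'-\hat g(t)$ satisfies
$$\sup_{t\le r^2}\|S_t\gamma'-\hat g(t)\|_*^2\le C\alpha+C'\lambda^{-1}.$$
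Let $\bar t=\min(t_*,r^2)$. By (4.7), $w(\bar t)\to0$ uniformly as $\lambda\to\infty$. With (4.6), this gives
$$\limsup_{\lambda\to\infty}\|S_{\bar t}\gamma'-S_{\bar t}\gamma\|_*\le C\alpha^{1/2}.\tag{4.8}$$

### 4.5. Verifying the iteration

Let $\alpha\to0$, choosing $\lambda$ sufficiently large for each $\alpha$. Proposition 4.1 gives (3.1) and (3.2), with $c_1=c\delta^2$. This constant does not depend on $\gamma$.

By (4.8), $S_{\bar t}\gamma'\to S_{\bar t}\gamma$ in $\|\cdot\|_*$. By (2.9), each derivative of $S_{\bar t}\gamma'$ is bounded independently of $\alpha$ and $\lambda$. Interpolation then shows that every derivative converges uniformly.

By (F1), for small $\alpha$ the solution $S_t\gamma'$ extends to $(0,T]$ and satisfies (3.3). This proves Proposition 3.1. ∎
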